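# The reverse Burnett conjecture without symmetry or smallness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Burnett conjectured that every solution of the Einstein–massless Vlasov system is a high-frequency limit of vacuum spacetimes. We prove that a smooth globally hyperbolic solution whose particle trajectories have no conjugate points is, on every compact set, a limit of smooth vacuum metrics. The convergence is uniform, and weak in $W^{1,p}$ for all $p<\infty$. No symmetry or smallness is assumed, and the time interval is arbitrary. In particular, the conclusion holds locally for every smooth solution. For finitely many null dusts we also obtain the sharp high-frequency bounds, again for large data.

## 1. Introduction

The stability theory of the Kerr family, for which Klainerman and Szeftel constructed their GCM spheres [KS], now covers the full subextremal range [Hi, Sz]. That theory, like the bounded $L^2$ curvature theorem [KRS], describes vacuum spacetimes whose curvature is under control. Without such control the vacuum equations are not closed under limits: gravitational waves of small amplitude and high frequency act on the metric like matter [Is, CB].

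In 1989 Burnett [Bu] conjectured that the possible limits are exactly the solutions of the Einstein–massless Vlasov system. One half of the conjecture says that every limit solves this system. Huneau and Luk proved this in generalized wave coordinates [HL2]. The other half, the *reverse Burnett conjecture*, says that every solution is a limit. It asserts that the vacuum equations contain the whole dynamics of a self-gravitating gas of massless particles. See [HL3] for a survey.

### 1.1. Previous results

The strongest results on the reverse conjecture that we know of are the following.

* Luk and Rodnianski [LR] treat two families of null dust. Their result is local, allows large and measure-valued data, and assumes angular regularity in a double null gauge.
* Touati [T1, T2] treats finitely many null dusts without symmetry, for solutions close to Minkowski space on $[0,1]\times\mathbb R^3$. His result is not uniform in the number of dusts.
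* Huneau and Luk [HL1, HL4] treat small $\mathbb U(1)$-symmetric solutions. The paper [HL4] gives the first limits that are not finite sums of dusts. Because of the symmetry, their Vlasov fields are singular measures in $3+1$ dimensions.

The construction of Vlasov limits without symmetry is stated as an open problem in both [HL4] and [T2].

### 1.2. Results

Spacetimes are smooth, connected, time-oriented and four-dimensional. A *smooth solution of the Einstein–massless Vlasov system* is a spacetime $(M,g)$ with a smooth function $f\ge0$ on the bundle of nonzero future null covectors. We require that $f$ is constant along the geodesic flow, that its support over each compact subset of $M$ is compact, and that
$$\operatorname{Ric}(g)_x=\int f(x,\xi)\,\xi\otimes\xi\;d\mu_x(\xi).$$
Here $\mu_x$ is the Lorentz invariant measure on the null cone.

**Theorem 1.** *Let $(M,g,f)$ be a globally hyperbolic smooth solution of the Einstein–massless Vlasov system. Assume that no null geodesic in the support of $f$ contains a pair of conjugate points. Then every compact set has a neighbourhood $U$ carrying smooth Lorentzian metrics $g_i$ with $\operatorname{Ric}(g_i)=0$ such that*
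$$g_i\to g\ \text{ uniformly on }U,\qquad \partial g_i\rightharpoonup\partial g\ \text{ in }L^p(U)\text{ for all }p<\infty .$$
*Moreover $\limsup_i\|\partial g_i\|_{L^p(U)}\le C\sqrt p$, with $C$ independent of $p$.*

**Corollary 2.**

1. *For every smooth solution, with no further hypothesis, the conclusion of Theorem 1 holds in a neighbourhood of each point.*
2. *For all $0<t_1<t_2$, the radiation universe $-dt^2+t\,|dx|^2$ on $[t_1,t_2]\times\mathbb T^3$ is a limit of smooth vacuum metrics in the same sense.*

*Proof.* Every point has a globally hyperbolic neighbourhood inside a convex normal neighbourhood, and there geodesics have no conjugate points. The radiation universe is a solution with $f$ a suitably normalized function of the length of the comoving momentum. Its universal cover is conformal to a half-space of Minkowski space, so its null geodesics have no conjugate points. ∎

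**Theorem 3.** *Let $(M,g)$ be globally hyperbolic with noncompact Cauchy hypersurfaces. Suppose that, for smooth functions $u_A,F_A$,*
$$\operatorname{Ric}(g)=\sum_{A=1}^N F_A^2\,du_A\otimes du_A,\qquad 2\nabla u_A\cdot\nabla F_A+(\Box u_A)F_A=0,$$
*where the vector fields $\nabla u_A$ are future null and pairwise nowhere proportional. Then every compact set has a neighbourhood on which there are smooth vacuum metrics $g_\lambda$, for all small $\lambda>0$, with*
$$|\partial^j(g_\lambda-g)|\le C\lambda^{1-j},\qquad j=0,1,2 .$$

These results have three limitations. We do not treat trajectories with conjugate points. We work on compact sets and claim nothing about spatial infinity. Finally, the convergence in Theorem 1 is that of [HL4], strengthened from $L^2$ to every $L^p$, but Burnett's original definition also asks for a uniform Lipschitz bound. We obtain that bound only in Theorem 3.

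### 1.3. Method

We approximate Vlasov matter by null dusts, and null dusts by waves whose frequencies have large fixed ratios. This strategy is due to Huneau and Luk [HL1, HL4]. As in Guès's approach to geometric optics [Gu], we build approximate solutions of arbitrarily high order, so that a stability estimate may lose a power of the wavelength $\lambda$.

The linearized equations have a coefficient of size $\lambda^{-1}$, so even such an estimate is not automatic. To prove it we use the fact that shifting a phase by a constant maps approximate solutions to approximate solutions. Modulating these $N$ parameters removes the large coefficient. The resulting transport equations are handled with a frequency cutoff and a commutation with $\Box$, two ideas taken from Touati [T1].

A single transport estimate, Lemma 3.1, then does three jobs. It solves the geometric optics hierarchy, it proves stability, and it controls the Einstein–null dust system uniformly in the number of dusts. Large coefficients enter only through Gronwall's inequality and a Carleman estimate, which is why no smallness is needed.

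## 2. Setting

### 2.1. Slabs and beams

A *slab* is $\mathbf M=[0,T]\times\Sigma$, with $\Sigma$ a closed connected 3-manifold, together with a smooth Lorentzian metric $g$ for which the slices $\Sigma_t$ are spacelike. The symbols $\nabla$, $\Box$ and $\langle\cdot,\cdot\rangle$ refer to $g$, which also identifies vectors with covectors. Pointwise norms refer to an auxiliary Riemannian metric. We write $D$ for derivatives tangent to the slices, $n$ for the future unit normal of $\Sigma_0$, and $\hat b$ for the trace reversal of a symmetric tensor $b$. On each slice put
$$\|v\|_{E^m}=\|v\|_{H^m}+\|\nabla v\|_{H^m},\qquad \|v\|_{X^m}=\|v\|_{E^m}+\|\Box v\|_{H^m}.$$

A *beam* $(\mathcal U,u,F)$ consists of:

* an open set $\mathcal U\subset\mathbf M$ and a smooth function $u$ on it such that $L=\nabla u$ is future null, and $\mathcal U$ is a union of integral curves of $L$, called *rays*, running from $\Sigma_0$ to $\Sigma_T$;
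* a function $F\in C_c^\infty(\mathcal U)$ with $\mathcal TF=0$, where $\mathcal T=2\nabla_L+\Box u$.

Rays are geodesics, and $\mathcal V=\operatorname{supp}F$ is a union of rays. The stress tensor $F^2du\otimes du$ is traceless and divergence free. We fix $\zeta\in C_c^\infty(\mathcal U)$ with $L\zeta=0$ and $\zeta=1$ near $\mathcal V$. Two beams are *transversal* if $L_A$ and $L_B$ are nowhere proportional on $\mathcal V_A\cap\mathcal V_B$.

Over $\mathcal U$ consider the bundles of symmetric tensors
$$\mathfrak F_0=\mathbb R\,du\otimes du\ \subset\ \mathfrak F_1=\{b:\ bL=0,\ \operatorname{tr}b=0\}\ \subset\ \mathfrak F_2=\operatorname{Sym}^2T^*\mathbf M .$$
They are parallel along rays. On $\mathfrak F_1$ the form $\langle b,b\rangle$ is nonnegative and not zero. A partition of unity on $\Sigma_0$ and parallel transport therefore give finitely many sections $e_1,e_2,\dots$ of $\mathfrak F_1$ with $\nabla_Le_j=0$ and $\sum\langle e_j,e_j\rangle=1$ on $\mathcal V$.

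Put $e(\theta)=\sum e_j\cos j\theta$. Primes denote $\theta$-derivatives and bars denote means in $\theta$. Define an odd trigonometric polynomial $h(x,\theta)$ with values in $\mathfrak F_1$ by
$$h'=\sqrt8\,Fe+\alpha\,du\otimes du,\qquad \mathcal T\alpha=2F^2-4F^2\langle e,e\rangle,\qquad \alpha|_{t=0}=0. \tag{2.1}$$
This is possible because $\alpha$ is even in $\theta$ and has mean zero. The function $h$ is supported in $\mathcal V$, and
$$\overline{\langle h',h'\rangle}=4F^2,\qquad \mathcal Th'+\big(\tfrac12\langle h',h'\rangle-2F^2\big)\,du\otimes du=0. \tag{2.2}$$
*Rescaling* a beam means replacing $(u,F)$ by $(cu,F/c)$ with $c>0$. This does not change the stress tensor, the tensor $du\otimes h'$, or the degree of $h$.

### 2.2. The reduced equations

For a second metric $\tilde g$ let $C=\Gamma(\tilde g)-\Gamma(g)$ and $\Upsilon^\rho=\tilde g^{\alpha\beta}C^\rho_{\alpha\beta}$. Then
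$$P(\tilde g):=-2\operatorname{Ric}(\tilde g)+\mathcal L_\Upsilon\tilde g=\tilde g^{\alpha\beta}\nabla_\alpha\nabla_\beta\tilde g+Q(\tilde g,\nabla\tilde g)+B(x,\tilde g). \tag{2.3}$$
Here $B$ is smooth and, by [Sh, Lemma 2.1], whose computation holds in any signature,
$$\begin{aligned}Q_{ij}=\tfrac12\tilde g^{ab}\tilde g^{pq}\big(&\nabla_i\tilde g_{pa}\nabla_j\tilde g_{qb}+2\nabla_a\tilde g_{jp}\nabla_q\tilde g_{ib}-2\nabla_a\tilde g_{jp}\nabla_b\tilde g_{iq}\\&-2\nabla_j\tilde g_{pa}\nabla_b\tilde g_{iq}-2\nabla_i\tilde g_{pa}\nabla_b\tilde g_{jq}\big).\end{aligned}$$
In particular, for a beam and a symmetric tensor $b$,
$$Q(g,du\otimes b)=\tfrac12\langle b,b\rangle\,du\otimes du+bL\otimes bL-du\otimes b^2L-b^2L\otimes du. \tag{2.4}$$
The Bianchi identity, with all operations taken with respect to $\tilde g$, gives
$$\Box_{\tilde g}\Upsilon+\operatorname{Ric}(\tilde g)\Upsilon=\operatorname{div}_{\tilde g}\widehat{P(\tilde g)}. \tag{2.5}$$

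We use three standard facts; see [Ri] and [Ta, Chapter 16].

**(F1)** The Cauchy data $(\tilde g,\partial_t\tilde g)|_{t=0}$ are parametrized by the lapse, the shift, $\Upsilon|_{t=0}$, the induced metric $\gamma$, and the momentum $\pi^{ij}=\mathrm{II}^{ij}-(\operatorname{tr}\mathrm{II})\gamma^{ij}$. They are smooth functions of these quantities and of the first tangential derivatives of the lapse, the shift and $\gamma$.

**(F2)** Suppose that $P(\tilde g)=-2\mathbf S$ on $[0,T]\times W$, where $W\subset\Sigma$ is open and $\mathbf S$ is traceless and divergence free for $\tilde g$. Suppose that on $\{0\}\times W$ we have $\Upsilon=0$ and the constraint equations with matter $\mathbf S$ hold. Then $\operatorname{Ric}(\tilde g)=\mathbf S$ at every point whose causal past lies in $[0,T]\times W$. For a compact set of points, this causal condition is stable under $C^0$ perturbations of the metric.

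**(F3)** A smooth solution of $P(\tilde g)=S$ continues as long as it stays bounded in $C^1$ and uniformly close to $g$. Under these bounds,
$$\|\tilde g-g\|_{E^m}(t)\lesssim\|\tilde g-g\|_{E^m}(0)+\int_0^t\|S-P(g)\|_{H^m}.$$
The $C^1$ norm suffices here, by Moser's inequalities, because the principal coefficients in (2.3) do not depend on $\nabla\tilde g$.

### 2.3. The main proposition

**Proposition 2.1.** *Consider $N$ pairwise transversal beams on a slab, with total stress tensor $\mathbf T$. Let $W\subset\Sigma$ be open, with $\operatorname{Ric}(g)=\mathbf T$ on $[0,T]\times W$. Let $K$ be compact with $J^-(K)\subset[0,T]\times W$. Assume one of the following:*

*(a) $\overline W\ne\Sigma$;*

*(b) $W=\Sigma$, and $\mathbf T$ is a positive definite quadratic form at some point of $\Sigma_0$.*

*Fix $p_*$. After a rescaling of the beams there are, for all small $\lambda>0$, smooth metrics $g_\lambda$ on $\mathbf M$ which are vacuum on $K$ and satisfy*
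$$\Big|\nabla^j\Big(g_\lambda-g-\lambda\sum_Ah_A(x,u_A/\lambda)\Big)\Big|\lesssim\lambda^{2-j},\qquad j=0,1,2. \tag{2.6}$$
*For even $p\le p_*$, and with $C$ depending only on the auxiliary metric,*
$$\limsup_{\lambda\to0}\|\nabla g_\lambda\|_{L^p(\mathbf M)}\le C\sqrt p\,\Big(\sum_A\sup|du_A\otimes h_A'|^2\Big)^{1/2}. \tag{2.7}$$

Sections 3–6 prove this proposition. We will solve $P(\tilde g)=Z$ on the whole slab, where
$$Z:=-2\operatorname{Ric}(g)+2\mathbf T .$$
The source $Z$ vanishes on $[0,T]\times W$. Implicit constants may depend on the slab and the beams, but never on $\lambda$.

## 3. Transport along rays

**Lemma 3.1.** *Let $\psi$ be supported in a fixed compact union of rays of $\mathcal U$, with $L\psi=w$ and $\psi|_{t=0}=0$. Then*
$$\|\psi\|_{X^m}(t)\lesssim\|w\|_{E^m}(0)+\int_0^t\|w\|_{X^m}.$$
*For $m=0$ the constant depends only on $T$, on $C^2$ bounds for $g$ and $g^{-1}$, on a $C^3$ bound for $u$, on a lower bound for $|Du|$, and on the uniform spacelikeness of the slices.*

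*Proof.* Let $m=0$. We have
$$\nabla^2\psi(L,\cdot)=\nabla w+O(|\nabla\psi|),\qquad L\Box\psi=\Box w-2\langle\nabla^2u,\nabla^2\psi\rangle+O(|\nabla\psi|). \tag{3.1}$$
Let $S$ be a surface on which $t$ and $u$ are constant, with connection $D_S$ and Laplacian $\Delta_S$. The symmetric tensor $\nabla^2u$ annihilates $L$, so it lies in the symmetric square of $L^\perp=\mathbb RL\oplus TS$. By the first identity in (3.1),
$$|\langle\nabla^2u,\nabla^2\psi\rangle|\lesssim|D_S^2\psi|+|\nabla w|+|\nabla\psi| .$$
Writing $\Box$ in a null frame adapted to $S$ gives in the same way
$$|\Delta_S\psi|\lesssim|\Box\psi|+|\nabla w|+|\nabla\psi| .$$

The Gauss curvature of $S$ is bounded, and $\psi|_S$ has compact support. Bochner's identity therefore gives $\int_S|D_S^2\psi|^2\lesssim\int_S|\Delta_S\psi|^2+|\nabla\psi|^2$. Integrating in $u$, we obtain on each slice
$$\|L\psi\|_{L^2}+\|\nabla_L\nabla\psi\|_{L^2}+\|L\Box\psi\|_{L^2}\lesssim\|w\|_{X^0}+\|\psi\|_{X^0}.$$
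At $t=0$ the equation bounds all derivatives of $\psi$ of order at most two by $|w|+|\nabla w|$. The $L^2$ estimate for transport and Gronwall's inequality prove the case $m=0$.

For general $m$ divide the equation by $Lt$. The commutator of $L/Lt$ with a tangential derivative is tangential. Apply the case $m=0$ to $D^I\psi$ for $|I|\le m$, sum, and use Gronwall's inequality again. Here we use that multiplication by a $C^2$ function is bounded on $X^0$, and that $\sum_{|I|\le m}\|D^I\psi\|_{X^0}$ is equivalent to $\|\psi\|_{X^m}$. The equivalence follows by expressing $\partial_t^2$ through $\Box$. ∎

**Lemma 3.2.** *Consider the system*
$$\begin{aligned}\Box\kappa&=\mathcal A(\kappa,\nabla\kappa,\nabla\psi,z),\\ 2L_A\psi_A&=\zeta_A\,\kappa(L_A,L_A),\qquad \psi_A|_{t=0}=0,\\ \nabla_{L_A}z_A&=\mathcal A_A(\kappa,\nabla\kappa,\nabla\psi,\Box\psi,z).\end{aligned} \tag{3.2}$$
*Here $\kappa$ is a symmetric tensor, $\psi_A$ is a function supported in $\operatorname{supp}\zeta_A$, and $z_A$ is a section of a vector bundle over $\mathcal U_A$. The maps $\mathcal A,\mathcal A_A$ are smooth, pointwise and affine, and $\mathcal A_A$ vanishes outside $\mathcal V_A$. For any smooth Cauchy data of $\kappa$, and any smooth initial values of $z_A$ supported in $\mathcal V_A$, there is a smooth solution on $\mathbf M$. Each $z_A$ is supported in $\mathcal V_A$.*

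*Proof.* Given $S\in C([0,T];C^\infty)$, solve $\Box\kappa=S$. Then solve the equations for $\psi$ and for $z$, and let $\Phi(S)$ be the resulting value of $\mathcal A$.

The map $\Phi$ is affine. For its linear part $\Phi_0$, the wave estimate, Lemma 3.1 and the transport estimate give successively
$$\|\kappa\|_{E^m}(t),\quad \|\psi\|_{X^m}(t),\quad \|z\|_{H^m}(t)\ \lesssim\ \int_0^t\|S\|_{H^m}.$$
Thus $\|\Phi_0S\|_{H^m}(t)\le C_m\int_0^t\|S\|_{H^m}$, and the iterates of $\Phi$ converge in $C([0,T];H^m)$ for every $m$. The map $\Phi$ gains a time derivative, so the fixed point is smooth. ∎

## 4. Correcting the constraints

In this section $D$ and $\Delta$ are the connection and the rough Laplacian of the metric $\gamma_0$ that $g$ induces on $\Sigma_0$. The unknown is a pair $v=(\phi,X)$ of a function and a vector field. Let $\Omega\subset\Sigma$ be an open set with smooth boundary and $\overline\Omega\neq\Sigma$.

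**Lemma 4.1.** *For every $\Lambda$ there are $\varepsilon,C>0$ such that every operator $\Delta+aD^2+bD+c$ with $|a|\le\varepsilon$ and $|b|,|c|\le\Lambda$ has a right inverse $L^2(\Omega)\to H^2(\Omega)$ of norm at most $C$.*

*Proof.* Choose $\Omega_1\Supset\Omega$ with $\overline{\Omega}_1\ne\Sigma$. Moving the critical points of a Morse function out of $\overline\Omega_1$ gives a function $\vartheta_0$ with $d\vartheta_0\neq0$ there. Put $\vartheta=e^{\beta\vartheta_0}$ with $\beta$ large. The Carleman estimate [Hö, Chapter VIII] states that, for large $\tau$,
$$\tau^{3/2}\|e^{\tau\vartheta}v\|_{L^2}+\tau^{1/2}\|e^{\tau\vartheta}Dv\|_{L^2}\lesssim\|e^{\tau\vartheta}\Delta v\|_{L^2},\qquad v\in C_c^\infty(\Omega_1).$$
The scalar estimate implies the one for sections, because first-order terms are absorbed.

By duality there is a linear operator $G$ such that $\Delta Gf=f$ on $\Omega_1$, where $f\in L^2(\Omega)$ is extended by zero, and
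$$\|e^{-\tau\vartheta}Gf\|_{L^2(\Omega_1)}\lesssim\tau^{-3/2}\|f\|_*,\qquad \|f\|_*:=\|e^{-\tau\vartheta}f\|_{L^2(\Omega)}.$$
Multiply the equation by $\chi^2e^{-2\tau\vartheta}Gf$, with a cutoff $\chi$ equal to one on $\Omega$, and integrate. This gives $\|DGf\|_*\lesssim\tau^{-1/2}\|f\|_*$. Interior regularity gives $\|D^2Gf\|_*\le C_\tau\|f\|_*$.

Choose $\tau$ large and then $\varepsilon$ small. Then $(aD^2+bD+c)G$ has norm at most $1/2$ for $\|\cdot\|_*$, and a Neumann series finishes the proof. ∎

The constraint map is
$$\mathcal C(\gamma,\pi)=\Big(-\tfrac12\big(R(\gamma)-|\pi|_\gamma^2+\tfrac12(\operatorname{tr}_\gamma\pi)^2\big),\ \operatorname{div}_\gamma\pi\Big).$$
Up to signs, its components are those of $\widehat{\operatorname{Ric}}(n,\cdot)$. We vary the data by
$$\gamma_v=e^\phi\gamma,\qquad \pi_v^{ij}=\pi^{ij}+D^iX^j+D^jX^i-\gamma_0^{ij}D_lX^l. \tag{4.1}$$
It is important that the second formula uses $\gamma_0$ and not $\gamma$, because the Ricci tensor of $\gamma$ will be unbounded.

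**Lemma 4.2.** *Fix $\Omega'\Subset\Omega$, $\Lambda$ and $m\geq 1$. There are $q,\varepsilon,C>0$ with the following property. Let $(\gamma,\pi)$ be smooth, with*
$$|\gamma-\gamma_0|\le\varepsilon,\qquad|D\gamma|+|\pi|+|R(\gamma)|\le\Lambda .$$
*Let $\mu(x,\gamma)$ be smooth and bounded by $\Lambda$ in $C^{m+2}$ for $\gamma$ in a fixed neighbourhood of $\gamma_0$. Put*
$$e=\|\mathcal C(\gamma,\pi)-\mu(\gamma)\|_{C^m(\Omega)},\qquad\Theta=1+\|(\gamma,\pi)\|_{C^{m+2}}.$$
*If $\Theta^qe\le\varepsilon$, there is a smooth $v$ on $\Omega$ with $\mathcal C(\gamma_v,\pi_v)=\mu(\gamma_v)$ and $\|v\|_{C^{m+1}(\Omega')}\le C\Theta^qe$.*

*Proof.* We have $R(\gamma_v)=e^{-\phi}(R(\gamma)-2\Delta_\gamma\phi-\frac12|d\phi|_\gamma^2)$. The $\gamma_0$-divergence of $\pi_v-\pi$ is $\Delta X+\operatorname{Ric}(\gamma_0)X$. Hence
$$\mathcal C(\gamma_v,\pi_v)-\mu(\gamma_v)=\mathcal C(\gamma,\pi)-\mu(\gamma)+\big(e^{-\phi}\gamma^{ij}D_iD_j\phi,\ \Delta X\big)+\mathcal G(x,v,Dv). \tag{4.2}$$
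Here $\mathcal G(x,0,0)=0$, and $\mathcal G$ is a polynomial of degree two in $Dv$. For small $v$, its coefficients and their first two $v$-derivatives are bounded in terms of $\Lambda$.

In dimension three $H^2\subset L^\infty\cap W^{1,6}$. So (4.2) defines a map from a ball of $H^2(\Omega)$ to $L^2(\Omega)$ with uniformly bounded first and second derivatives. Lemma 4.1 applies to its linearization at zero. The inverse function theorem gives a solution with $\|v\|_{H^2}\lesssim e$.

Now apply interior elliptic estimates to (4.2), multiplying its first component by $e^\phi$. They bound $v$ successively in $W^{2,3}$, in $W^{2,4}\subset C^{1,1/4}$, and in $C^{j,1/4}$ for $j\le m+1$. Each step costs a fixed power of $\Theta$. The same argument shows that $v$ is smooth. ∎

When the constraints must hold on all of $\Sigma$, we also vary the matter. In case (b), fix concentric balls $B''\Subset B'\Subset B\subset\Sigma_0$ such that $\mathbf T$ is positive definite over $\overline B$. For a spacetime vector field $Y$ along $\Sigma_0$, supported in $B$, put $c_A(Y)=du_A(Y)/du_A(n)$. Then
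$$\sum_Ac_A(Y)\,F_A^2\,(du_A\otimes du_A)(n,\cdot)=\mathbf T(Y,\cdot), \tag{4.3}$$
and the map $Y\mapsto\mathbf T(Y,\cdot)$ is invertible over $\overline B$.

## 5. Approximate solutions of arbitrary order

### 5.1. Profiles and frequencies

Let $\theta\in\mathbb T^N$ and $\partial_A=\partial/\partial\theta_A$. A *profile* is a real, tensor-valued trigonometric polynomial $a=\sum a_\nu(x)e^{i\nu\cdot\theta}$ with smooth coefficients, such that $\operatorname{supp}a_\nu\subset\mathcal V_A$ whenever $\nu_A\ne0$. Products of profiles are profiles. A profile splits into:

* its mean $\bar a$;
* its *pure parts* $[a]_A$, which collect the modes in which only $\nu_A$ is nonzero;
* its *mixed part*, which collects the remaining modes.

Put $\Box_\theta=\sum\langle L_A,L_B\rangle\partial_A\partial_B$. This operator annihilates means and pure parts. It multiplies the mode $\nu$ by $-\langle\xi_\nu,\xi_\nu\rangle$, where $\xi_\nu=\sum\nu_A\,du_A$.

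Given an integer $d$, rescale the $A$-th beam by $R^A$. For large $R$, and $0<|\nu|\le d$, the following holds on $\bigcap_{\nu_A\ne0}\mathcal V_A$:
$$\xi_\nu|_{T\Sigma_t}\ne0,\qquad\text{and}\qquad\langle\xi_\nu,\xi_\nu\rangle\ne0\ \text{ if }\nu\text{ is mixed}. \tag{5.1}$$
Indeed, the largest index occurring in $\nu$ dominates $\xi_\nu$. The product of the terms with the two largest indices dominates $\langle\xi_\nu,\xi_\nu\rangle$, and it is nonzero by transversality. Thus $\Box_\theta$ is invertible on mixed profiles of degree at most $d$.

We will perform finitely many operations on profiles. The degrees they produce are bounded in terms of the number of steps and the degrees of the $h_A$, independently of $R$. We choose $d$ larger than all these degrees, and then fix $R$.

We look for finite sums
$$\tilde g=g+\lambda\sum_Ah_A(x,\theta_A)+\sum_{j\ge2}\lambda^jg_j(x,\theta),\qquad \varphi_A=u_A+\sum_{j\ge1}\lambda^{2j}\varphi_{A,j}(x), \tag{5.2}$$
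where $g_j$ is a profile of parity $(-1)^j$ under $\theta\mapsto-\theta$. In the end we substitute $\theta=\varphi/\lambda$. Before doing so, we compute all geometric quantities with $\nabla$ replaced by
$$\mathbf D=\nabla+\lambda^{-1}\sum_Ad\varphi_A\,\partial_A .$$

Since $\Box_\theta h_A=0$, both $\mathcal E:=P(\tilde g)-Z$ and $\Upsilon$ are smooth functions of $(\lambda,x,\theta)$ near $\lambda=0$. Their Taylor coefficients $\mathcal E_j$ and $\Upsilon_j$ are profiles. They have parity $(-1)^j$, because everything is invariant under $(\lambda,\theta)\mapsto(-\lambda,-\theta)$. Moreover $\Upsilon_0=\sum\widehat{h'_A}L_A=0$. It follows from (2.3) that
$$\operatorname{Ric}(\tilde g)=O(1). \tag{5.3}$$

### 5.2. The construction

Let $\mathcal D$ be the set of points whose causal past lies in $[0,T]\times W$. It is an open past set, and $\mathcal D\cap\Sigma_0=\{0\}\times W$.

**Lemma 5.1.** *For every $k\ge1$, if $d$ is large enough, there are sums (5.2) with $\mathcal E=O(\lambda^k)$ on $\mathbf M$ and $\Upsilon=O(\lambda^k)$ on $\mathcal D$.*

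*Proof.* By (2.4) and $B(x,g)=-2\operatorname{Ric}(g)$,
$$\mathcal E_0=\Box_\theta g_2+\sum_A\Big(\mathcal T_Ah_A'+\big(\tfrac12\langle h_A',h_A'\rangle-2F_A^2\big)du_A\otimes du_A\Big)+\text{mixed terms}.$$
The sum vanishes by (2.2), and a choice of $g_2$ cancels the mixed terms. This proves the case $k=1$. Assume now that the statement holds for $k$.

**Step 1: improving $\mathcal E$.** Make the replacements
$$\tilde g\to\tilde g+\lambda^k\kappa(x)+\lambda^{k+1}\sum_Az_A(x,\theta_A)+\lambda^{k+2}y(x,\theta),\qquad\varphi_A\to\varphi_A+\lambda^k\psi_A(x).$$
Here $z_A$ is pure and $y$ is mixed, with the parities required in (5.2). For odd $k$ we take $\kappa=0$ and $\psi=0$.

The quantities $\tilde g$ and $\mathbf D\tilde g$ change by $O(\lambda^k)$, and $\mathbf D^2\tilde g$ changes by $O(\lambda^{k-1})$. For $k\ge2$, the terms of $\mathcal E$ that are nonlinear in the correction are therefore $O(\lambda^{2k-1})=O(\lambda^{k+1})$. For $k=1$ they are also $O(\lambda^{k+1})$, because then $\tilde g$ changes only by $O(\lambda^2)$.

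The coefficient $\mathcal E_{k-1}$ changes by
$$\sum_A\big(2L_A\psi_A-\kappa(L_A,L_A)\big)h_A'' .$$
This vanishes if we impose the second equation of (3.2). The coefficient $\mathcal E_k$ changes by
$$\Box\kappa+\sum_A\big(\mathcal T_Az_A'+\mathcal N_Az_A+(\Box\psi_A)h_A'\big)+\mathcal R(\kappa,\nabla\kappa,\nabla\psi)+\mathcal M(z)+\Box_\theta y. \tag{5.4}$$
Here $\mathcal R$ is pointwise and linear, and its coefficients are known profiles. The term $\mathcal M(z)$ collects the products of $h_A$ with $z_B$ for $A\ne B$, so it is mixed. The products with $A=B$ are, by (2.4) and omitting the index $A$,
$$\mathcal Nz=-z(L,L)h''+\langle h',z'\rangle\,du\otimes du-du\otimes h'z'L-h'z'L\otimes du. \tag{5.5}$$

We require the mean and the pure parts of (5.4) to cancel those of $\mathcal E_k$. For odd $k$ the condition on the mean is empty, by parity.

Multiplication by $h$ raises degrees, so we must check that these equations close on trigonometric polynomials. By (5.5), $\mathcal N$ lowers the filtration:
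$$\mathfrak F_2\to\mathfrak F_1\to\mathfrak F_0\to0 .$$
Let $d_0$ bound the degrees of the source terms and of the initial values chosen in Step 2. Consider the sums $z^{(0)}+z^{(1)}+z^{(2)}$ in which $z^{(j)}$ takes values in $\mathfrak F_j$, has mean zero and parity $(-1)^{k+1}$, and has degree at most $d_0+(2-j)\deg h$. They form a vector bundle of finite rank. This bundle is preserved by $\nabla_L$ and by $z\mapsto\partial_\theta^{-1}(\mathcal Nz-\overline{\mathcal Nz})$.

Our equations therefore have the form (3.2); for odd $k$ only the last equation is present. We solve them by Lemma 3.2, and then choose $y$ to cancel the mixed part. Now $\mathcal E=O(\lambda^{k+1})$, for any choice of initial values.

**Step 2: the initial values.** The correction leaves $\Upsilon_j$ unchanged for $j<k$. It changes $\Upsilon_k$ by
$$\beta+\sum_A\big(\widehat{z_A'}L_A+\mathcal R_A(\kappa,\nabla\psi_A)\big),\qquad\beta:=\operatorname{div}\hat\kappa ,$$
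where $\mathcal R_A$ is pointwise, linear, and pure in $\theta_A$. We will arrange that the new coefficient satisfies
$$[\Upsilon_k]_A=0,\qquad\overline{\Upsilon}_k=0,\qquad\nabla_n\overline\Upsilon_k=0\qquad\text{on }\{0\}\times W. \tag{5.6}$$

At $t=0$ we have $\psi_A=0$, so $\nabla\psi_A$ is a pointwise linear function of $\kappa$. The map $b\mapsto\hat bL_A$ is onto. We can therefore satisfy the first condition by taking $z_A|_{t=0}$ to be a pointwise affine function of $\kappa|_{t=0}$. For odd $k$ the other two conditions hold by parity.

Let $k$ be even. Choose the Cauchy data of $\kappa$ by linearizing (F1) and (4.1) at $g$. We keep the lapse and shift fixed, leave $v$ free, and prescribe $\beta|_{t=0}$ so that the second condition in (5.6) holds. At $t=0$ the quantities $\kappa,\nabla\kappa,\nabla\psi,z$ are then pointwise affine functions of $(v,Dv)$. By the first equation of (3.2), so is $\Box\kappa$.

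Linearize (2.3) at $g$, reverse the trace, and contract with $n$. The covector $\widehat{\mathcal L_\beta g}(n,\cdot)$ equals $\nabla_n\beta$ plus tangential derivatives of $\beta$, and the latter are prescribed. Hence
$$\nabla_n\beta=2\,\delta\widehat{\operatorname{Ric}}[\kappa](n,\cdot)+\widehat{\Box\kappa}(n,\cdot)+O(\kappa)+\text{known terms}, \tag{5.7}$$
where $O(\kappa)$ is pointwise and linear in $\kappa$. Up to such a term and constant factors, the first term on the right is the linearized constraint map. By (4.2), the third condition in (5.6) is therefore a linear system
$$\Delta v+bDv+cv=r$$
with smooth coefficients and right-hand side on $\Sigma$.

In case (a), we solve this system near $\overline W$ by Lemma 4.1 and cut off. The solution is smooth by elliptic regularity.

In case (b), we solve it outside $\overline{B''}$ and cut off, which leaves a smooth error supported in $B'$. Then we add $c_A(Y)h_A$ to $z_A|_{t=0}$. This does not change $\Upsilon_k|_{t=0}$. By (5.5) and (2.2) it changes $\Box\kappa|_{t=0}$ by $-4\sum c_AF_A^2\,du_A\otimes du_A$. By (5.7) and (4.3) it changes $\nabla_n\beta$ by $-4\mathbf T(Y,\cdot)$. A suitable $Y$ cancels the error.

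**Step 3: $\Upsilon_k=0$ on $\mathcal D$.** On $\mathcal D$ we have $P(\tilde g)=\mathcal E=O(\lambda^{k+1})$. So the right side of (2.5) is $O(\lambda^k)$. Its coefficient of $\lambda^k$ is a sum of $\theta$-derivatives and has mean zero. The left side is
$$\tilde g^{\alpha\beta}\mathbf D_\alpha\mathbf D_\beta\Upsilon^\rho+2\tilde g^{\alpha\beta}C^\rho_{\alpha\sigma}\mathbf D_\beta\Upsilon^\sigma-\Upsilon^\beta\mathbf D_\beta\Upsilon^\rho+\mathcal W^\rho_\sigma\Upsilon^\sigma, \tag{5.8}$$
where $\mathcal W$ is the sum of $\tilde g^{\alpha\beta}\mathbf D_\alpha C_\beta$, terms quadratic in $C$, and $\operatorname{Ric}(\tilde g)$.

We have $C=\sum C_A+O(\lambda)$, where, omitting $A$ on the right,
$$2(C_A)_{\rho\alpha\sigma}=L_\alpha h'_{\rho\sigma}+L_\sigma h'_{\rho\alpha}-L_\rho h'_{\alpha\sigma}.$$
Therefore
$$C_A(L_A,\cdot)=0,\qquad h_A(L_A,\cdot)=0. \tag{5.9}$$
Together with (5.3), this gives $\mathcal W=O(1)$.

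The coefficient of $\lambda^{k-2}$ in (5.8) is $\Box_\theta\Upsilon_k$. Hence $\Upsilon_k$ has no mixed part.

The coefficient of $\lambda^{k-1}$ is $\Box_\theta\Upsilon_{k+1}+\mathcal O\Upsilon_k$, where
$$\mathcal O=\sum_A\mathcal T_A\partial_A-\sum_{A,B,B'}h_A(L_B,L_{B'})\partial_B\partial_{B'}+2\sum_{A,B}C_A(L_B,\partial_B\,\cdot\,).$$
Since $\Upsilon_k$ has no mixed part, (5.9) shows that the last two sums contribute only mixed terms. Hence $\mathcal T_A\partial_A[\Upsilon_k]_A=0$, and (5.6) gives $[\Upsilon_k]_A=0$ on $\mathcal D$. So $\Upsilon_k$ is independent of $\theta$ there.

Finally take the mean of the coefficient of $\lambda^k$. The term $\Box_\theta\Upsilon_{k+2}$ has mean zero. So does $\mathcal O\Upsilon_{k+1}$: only the pure part $[\Upsilon_{k+1}]_A$ can pair with $h_A$ or $C_A$ to produce a mean, and these pairings vanish by (5.9). The quadratic term in (5.8) is now $O(\lambda^{2k})$. What remains is a homogeneous linear wave equation for $\overline\Upsilon_k$. Its Cauchy data vanish by (5.6). Hence $\Upsilon_k=0$ on $\mathcal D$, which completes the induction. ∎

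## 6. Exact solutions

Fix a large $k$ in Lemma 5.1, and let $g_a$ be the metric obtained by substituting $\theta=\varphi/\lambda$. Put $\Box_a=g_a^{\alpha\beta}\nabla_\alpha\nabla_\beta$, and let $\mathcal P$ be the linearization of $P$ at $g_a$. By (2.3),
$$\mathcal P\eta=\Box_a\eta-\lambda^{-1}\sum_A\eta(L_A,L_A)\,h_A''+O(|\eta|+|\nabla\eta|). \tag{6.1}$$

### 6.1. Linear stability

**Lemma 6.1.** *Every smooth symmetric tensor $\eta$ on $[0,t]\times\Sigma$ satisfies*
$$\|\eta\|_{E^0}(t)\lesssim\lambda^{-1}\Big(\|\eta\|_{E^0}(0)+\int_0^t\|\mathcal P\eta\|_{L^2}\Big).$$

*Proof.* **Phase shifts.** Let $V_A$ be $\lambda^{-1}\partial_A\tilde g$, evaluated at $\theta=\varphi/\lambda$. It is supported in $\mathcal V_A$, and
$$V_A=O(1),\qquad\nabla V_A=\lambda^{-1}du_A\otimes h_A''+O(1).$$
The identity $P(\tilde g)=Z+\mathcal E$ also holds at $\theta=\varphi/\lambda+c$, for every constant $c$. Differentiating in $c_A$ gives $\mathcal PV_A=\lambda^{-1}\partial_A\mathcal E=O(1)$. Hence, for any function $\psi$,
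$$\mathcal P(\psi V_A)=2\lambda^{-1}(L_A\psi)\,h_A''+O(|\psi|+|\nabla\psi|+|\Box_a\psi|). \tag{6.2}$$

**Smoothing.** Let $S_\lambda$ be a Friedrichs mollifier on $\Sigma$ at scale $\lambda$. It is bounded on each $H^j$, and it maps $H^j$ to $H^{j+1}$ with norm $O(\lambda^{-1})$. Also $\|(1-S_\lambda)w\|_{L^2}\lesssim\lambda\|w\|_{H^1}$. Its commutator with a smooth differential operator of order $j$ is uniformly bounded from $H^{j-1}$ to $L^2$. We claim that
$$\|S_\lambda w\|_{X^0}+\lambda\|\nabla^2S_\lambda w\|_{L^2}\lesssim\|w\|_{E^0}+\|\Box_aw\|_{L^2}. \tag{6.3}$$

Write $\Box/g^{00}=\partial_t^2+A_1\partial_t+A_2$, where $A_j$ is a smooth tangential operator of order $j$. The difference $\Box/g^{00}-\Box_a/g_a^{00}$ contains no $\partial_t^2$. Its coefficients are $O(\lambda)$ and have bounded first derivatives. Thus $\Box w/g^{00}=r_0+\lambda r_1$, where $\|r_0\|_{L^2}+\|r_1\|_{H^{-1}}$ is bounded by the right side of (6.3).

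Applying $S_\lambda$ and commuting it with $A_1$ and $A_2$ bounds $\Box S_\lambda w$. The smoothing property bounds $\lambda D\nabla S_\lambda w$. We recover $\lambda\partial_t^2S_\lambda w$ from these two bounds. This proves (6.3).

**Modulation.** Write $\eta=\eta_0+\sum\psi_AV_A$, where
$$2L_A\psi_A=\zeta_AS_\lambda w_A,\qquad w_A=\zeta_A\,\eta_0(L_A,L_A),\qquad\psi_A|_{t=0}=0. \tag{6.4}$$
After substituting $\eta_0=\eta-\sum\psi_BV_B$, this is a linear transport system whose coupling is bounded on every $H^m$. It therefore has a smooth solution, with $\psi_A$ supported in $\operatorname{supp}\zeta_A$. Put
$$\mathcal Y(t)=\|\eta_0\|_{E^0}+\sum_A\big(\|\psi_A\|_{X^0}+\lambda\|\nabla^2\psi_A\|_{L^2}\big).$$
Then $\mathcal Y(0)\lesssim\|\eta\|_{E^0}(0)$. Since $g_a-g=O(\lambda)$, we also have $\|\Box_a\psi_A\|_{L^2}\lesssim\mathcal Y$.

By (6.1) and (6.2), the terms of $\mathcal P\eta$ with a factor $\lambda^{-1}$ combine to
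$$\lambda^{-1}\sum_A\big((S_\lambda-1)w_A\big)h_A'' .$$
The $L^2$ norm of this expression is $O(\mathcal Y)$. Therefore
$$\|\Box_a\eta_0\|_{L^2}\lesssim\|\mathcal P\eta\|_{L^2}+\mathcal Y .$$
The same bound follows for $\|w_A\|_{E^0}+\|\Box_aw_A\|_{L^2}$.

We now estimate the three parts of $\mathcal Y$. The energy estimate for $\Box_a$ controls $\eta_0$; it is uniform because $g_a$ is bounded in $C^1$. Lemma 3.1 and (6.3) control $\|\psi_A\|_{X^0}$. Differentiating (6.4) twice and using (6.3) controls $\lambda\nabla^2\psi_A$. Together these give
$$\mathcal Y(t)\lesssim\|\eta\|_{E^0}(0)+\int_0^t\big(\|\mathcal P\eta\|_{L^2}+\mathcal Y\big).$$
Gronwall's inequality and $\|\eta\|_{E^0}\lesssim\lambda^{-1}\mathcal Y$ finish the proof. ∎

### 6.2. Exact initial data

In case (a), choose an open set $W'\Subset W$ with $J^-(K)\subset[0,T]\times W'$. In case (b), put $W'=\Sigma$.

**Lemma 6.2.** *If $k$ is large enough, there are smooth Cauchy data on $\Sigma$ which differ from those of $g_a$ by $O(\lambda^{14})$ in $E^6$, and which satisfy the vacuum constraints and $\Upsilon=0$ on $W'$.*

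*Proof.* The data $(\gamma,\pi)$ of $g_a$ satisfy $\gamma-\gamma_0=O(\lambda)$ and $|D\gamma|+|\pi|\lesssim1$. The Gauss equation and (5.3) give $|R(\gamma)|\lesssim1$. Their $C^m$ norms are $O(\lambda^{-m})$. By Lemma 5.1 and (2.3), both $\mathcal C(\gamma,\pi)$ and $\Upsilon$ are $O(\lambda^{k-1-m})$ in $C^m(W)$.

In case (a), apply Lemma 4.2 with $\mu=0$, $m=6$ and $W'\Subset\Omega'\Subset\Omega\Subset W$. Take $\chi\in C_c^\infty(\Omega')$ equal to one on $W'$. In (F1) keep the lapse and shift, and use $(\gamma_{\chi v},\pi_{\chi v})$ and $(1-\chi)\Upsilon$. The power of $\lambda$ that is lost does not depend on $k$, so the claim follows.

In case (b) we first vary the amplitudes. Near $\Sigma_0$ put
$$g^Y=g_a+\lambda\sum_Ac_A(Y)\,h_A(x,\varphi_A/\lambda),$$
with $c_A$ independent of $t$, and with $Y$ in a finite-dimensional space chosen below. As in (5.3), $\operatorname{Ric}(g^Y)$ is a smooth function of $(Y,\lambda,x,\theta)$. By (2.2)–(2.4), its mean at $\lambda=0$ is
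$$\sum_A\big(1-(1+c_A)^2\big)F_A^2\,du_A\otimes du_A .$$

Apply (4.1) to the data of $g^Y$ and evaluate $\mathcal C$. As in Lemma 4.2, this gives a map of $(v,Y)$, with $v\in H^2(\Sigma)$, into $L^2(\Sigma)$, whose first and second derivatives are uniformly bounded. Its linearization at zero is $\mathcal A_\lambda v+\mathcal B_\lambda Y$, where
$$\mathcal A_\lambda=\Delta+O(\lambda)D^2+O(1)D+O(1).$$
For fixed $Y$, the function $\mathcal B_\lambda Y$ is bounded. By (5.1) and (4.3) it converges weakly, hence in $H^{-1}$, to a limit $\mathcal BY$ whose components are those of $2\mathbf T(Y,\cdot)$ up to signs.

We claim that the linearization has a uniformly bounded right inverse. Let $\|r\|_{L^2}\le1$.

1. Lemma 4.1 on $\Sigma\setminus\overline{B''}$ and a cutoff give $v_1$, bounded in $H^2$, such that $r_1=r-\mathcal A_\lambda v_1$ is supported in $B'$ and bounded in $L^2$.
2. The embedding $L^2\subset H^{-1}$ is compact. So for each $\varepsilon>0$ there is a finite set of smooth fields $Y$, supported in $B$, such that every possible $r_1$ is within $\varepsilon$ of some $\mathcal BY$ in $H^{-1}$. We let $Y$ range over their span. For small $\lambda$, the remainder $r_2=r_1-\mathcal B_\lambda Y$ satisfies $\|r_2\|_{H^{-1}}\le2\varepsilon$ and $\|r_2\|_{L^2}\le C_\varepsilon$.
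3. Put $v_2=(\Delta-1)^{-1}r_2$. Then $\|\mathcal A_\lambda v_2-r_2\|_{L^2}\lesssim\varepsilon+\lambda C_\varepsilon$.

Choose $\varepsilon$ small, and then $\lambda$ small. We have solved the linear equation with bounded $(v,Y)$ and an error of norm at most $1/2$. Iteration proves the claim.

The inverse function theorem now gives an exact solution with $\|v\|_{H^2}+|Y|\lesssim\lambda^{k-1}$. The elliptic estimates in the proof of Lemma 4.2, applied to the data of $g^Y$, show that $v$ is smooth. They bound it in $C^7$ with a loss of a power of $\lambda$ independent of $k$. Finally we set $\Upsilon=0$ in (F1). ∎

### 6.3. Proof of Proposition 2.1

Take $k\ge14$ as in Lemma 6.2, and solve $P(g_\lambda)=Z$ with the data of that lemma. Put $\eta=g_\lambda-g_a$. Suppose that on some interval $[0,t_*]$
$$\|\eta\|_{E^0}\le\lambda^{12},\qquad|\eta|+|\nabla\eta|\le\lambda. \tag{6.5}$$

Then $g_\lambda$ is bounded in $C^1$, and (F3) gives $\|\eta\|_{E^6}\lesssim\lambda^{-6}$. Interpolation gives $\|\eta\|_{E^3}\lesssim\lambda^3$. By Sobolev embedding,
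$$|\eta|+|\nabla\eta|+|D\nabla\eta|\lesssim\lambda^3 .$$
The equation
$$g_\lambda^{\alpha\beta}\nabla_\alpha\nabla_\beta\eta=-\mathcal E+O(\lambda^{-1}|\eta|+|\nabla\eta|)$$
then gives $|\nabla^2\eta|\lesssim\lambda^2$. By Taylor's formula,
$$\mathcal P\eta=-\mathcal E+O\big(|\eta||\nabla^2\eta|+\lambda^{-1}|\eta|^2+|\nabla\eta|^2\big),$$
so $\|\mathcal P\eta\|_{L^2}\lesssim\lambda^{14}$. Lemma 6.1 gives $\|\eta\|_{E^0}\lesssim\lambda^{13}$.

For small $\lambda$ this improves both bounds in (6.5). By (F3), the solution is smooth on all of $\mathbf M$ and satisfies these estimates there. They imply (2.6). By (F2), $g_\lambda$ is vacuum on $K$.

For (2.7), note that $\nabla g_\lambda=\sum du_A\otimes h_A'(x,u_A/\lambda)+O(\lambda)$. For even $p\le p_*$, the function $|\sum du_A\otimes h_A'(x,\theta_A)|^p$ is a profile, and we may assume that its degree is at most $d$. By (5.1) and nonstationary phase, its integral at $\theta=u/\lambda$ converges to the integral of its mean. For fixed $x$, the summands are independent bounded random variables on $\mathbb T^N$ with mean zero. The Khintchine–Hoeffding inequality gives (2.7). ∎

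## 7. From Vlasov matter to beams

Let $(M,g,f)$ be as in Theorem 1, with $f\not\equiv0$, and let $K\subset M$ be compact. By [BS], we may write $M=\mathbb R\times\Sigma^M$ with spacelike Cauchy slices, $g=-\mathsf N^2dt^2+\gamma_t$, and $K\subset\{0<t<T\}$. Causal pasts are taken in $\{t\ge0\}$.

If $\Sigma^M$ is compact, put $W_0=W=\Sigma^M$. Otherwise choose relatively compact open sets with
$$J^-(K)\subset[0,T]\times W_0,\qquad J^-([0,T]\times\overline W_0)\subset[0,T]\times W .$$

Label each affinely parametrized null geodesic by its position $y$ and spatial momentum $\xi$ at $t=-1$. The geodesics in $\operatorname{supp}f$ that meet $[0,T]\times\overline W$ form a compact set. Multiply $f$ by a cutoff in $(y,\xi)$ that equals one on this set, and let $\mathbf T$ be the stress tensor of the result. Then $\operatorname{Ric}(g)=\mathbf T$ on $[0,T]\times W$.

### 7.1. Decomposition on the fixed background

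**Lemma 7.1.** *For small $\delta>0$ there are $O(\delta^{-2})$ beams in a fixed compact part of $[0,T]\times\Sigma^M$, no two of which share a ray, such that*
$$\mathbf T_\delta:=\delta^2\sum_AF_A^2\,du_A\otimes du_A\longrightarrow\mathbf T\quad\text{in }C^\infty .$$
*Each $\mathcal U_A$ has coordinates $(t,z)$, $|z|<4$, in which the rays are the lines $z=\mathrm{const}$, $u_A$ is an affine function of $z^1$, and $F_A$ is supported in $|z|\le1$. The coordinate maps, their inverses, $u_A$, $|Du_A|^{-1}$ and $F_A^2$ are bounded in every $C^m$, uniformly in $A$ and $\delta$.*

*Proof.* Near a point $(y_0,\xi_0)$ of the support, choose coordinates $y$ with $\xi_3>0$. Write
$$y=(\omega^1,\omega^2,z^1),\qquad\xi=a\,(z^2,z^3,1).$$
Let $\Gamma_{\omega,z}(s)$ be the geodesic with $a=1$, where $s=0$ at $t=-1$. For fixed $\omega$, these geodesics issue from the arc $\{(y^1,y^2)=\omega\}$ in the slice $t=-1$.

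Let $J$ be the Jacobi field of a variation $\dot z$. Since all these geodesics are null, $\langle\Gamma',J\rangle$ is constant along $\Gamma$, and it equals $\dot z^1$. Suppose that $J$ is tangent to the central geodesic at some time in $[0,T]$. Then $\dot z^1=0$, so $J(0)=0$. For a suitable constant $c$, the Jacobi field $J-cs\Gamma'$ vanishes at two points. There are no conjugate points, so $J=cs\Gamma'$. Thus $\dot\xi=c\xi$, and $\dot\xi_3=0$ forces $\dot z=0$.

It follows that, for $(\omega,z)$ in a small enough patch, $(t,z)$ are coordinates on a tube $\mathcal U_\omega$. On this tube $u_\omega=z^1$ satisfies $\nabla u_\omega=\Gamma'$. By a partition of unity, it is enough to decompose the stress tensor of a distribution $f$ supported well inside one such patch.

The invariant measure on the bundle of null cones is $d\mathrm{vol}_g\,d\mu_x=ds\,dy\,d\xi$. Testing the stress tensor against a tensor field therefore shows that it equals
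$$\int\rho_\omega\,du_\omega\otimes du_\omega\,d\omega,\qquad\text{where}\quad\rho_\omega\,d\mathrm{vol}_g=\mathfrak m(\omega,z)\,ds\,dz,\quad\mathfrak m=\int_0^\infty f\,a^3\,da .$$
Replace $\mathfrak m$ by $\chi(z)^2(\mathfrak m+\delta)$, where $\chi$ is a cutoff equal to one on the support. The new density is the square of a smooth function $F_\omega$. Invariance of $ds\,dz$ under the flow of $\nabla u_\omega=\partial_s$ gives $\mathcal TF_\omega=0$. Then replace the integral by its Riemann sum over a translate of $\delta\mathbb Z^2$. The total error tends to zero in $C^\infty$. A fixed affine change of $z$ gives the stated normalization.

Two of these beams can share a ray only if their arcs meet. Arcs from the same patch are disjoint. For two different patches, the pairs $(\omega,\omega')\in\mathbb R^4$ whose arcs meet lie in the smooth image of a 3-manifold, which has measure zero. So for almost every choice of the translates, all the arcs are disjoint. ∎

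If $\Sigma^M$ is noncompact, choose a compact connected smooth domain whose interior contains $\overline W$ and the projections of all the tubes. Embed it in its double $\Sigma$, and extend $\mathsf N$ and $\gamma_t$ smoothly. If $\Sigma^M$ is compact, put $\Sigma=\Sigma^M$. In both cases we are now on a slab, and we put $Z=-2\operatorname{Ric}(g)+2\mathbf T$.

In the compact case $f$ is positive on an open subset of some null cone over $\Sigma_0$. So $\mathbf T$ is positive definite at that point.

### 7.2. Solving the Einstein–null dust system

**Proposition 7.2.** *For small $\delta$ there is a smooth metric $g^\delta$ on the slab, with $O(\delta^{-2})$ pairwise transversal beams $(\tilde u_A,\delta\tilde F_A)$, whose total stress tensor equals $\operatorname{Ric}(g^\delta)$ on $[0,T]\times W_0$. As $\delta\to0$, we have $g^\delta\to g$ in $C^2$. The functions $\tilde u_A$ equal $u_A$ on $\Sigma_0$ and are uniformly bounded in $C^2$. The functions $\tilde F_A$ and $|D\tilde u_A|^{-1}$ are uniformly bounded.*

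*Proof.* Put $\rho_A=F_A^2$. For a metric $\tilde g$ near $g$, let $\tilde u_A$ solve its eikonal equation with initial value $u_A$. Let $\tilde\rho_A$ solve
$$\tilde L_A\tilde\rho_A+(\Box_{\tilde g}\tilde u_A)\tilde\rho_A=0, \tag{7.1}$$
where $\tilde L_A$ is the $\tilde g$-gradient of $\tilde u_A$. Put $\mathbf T_\delta[\tilde g]=\delta^2\sum\tilde\rho_A\,d\tilde u_A\otimes d\tilde u_A$. We will solve
$$P(\tilde g)=Z-2\mathbf T_\delta[\tilde g]. \tag{7.2}$$

**Step 1: initial data.** First take $\tilde\rho_A=\rho_A$ on $\Sigma_0$. The matter terms in the constraints are then functions $\mu(x,\gamma)$ that are smooth uniformly in $\delta$. By Lemma 7.1, the data of $g$ satisfy these constraints on $W$ up to an error that tends to zero in $C^\infty$.

In the noncompact case, Lemma 4.2 with $m=12$ and a cutoff give exact solutions on a set $W'\Subset W$, chosen so that $J^-([0,T]\times\overline W_0)\subset[0,T]\times W'$.

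In the compact case the same argument leaves a small smooth error supported in $B'$. By (4.3), applied with the new data, we remove it by multiplying the initial value of each $\tilde\rho_A$ by $1+c_A(Y)$, with $Y$ small.

In both cases we keep the lapse and shift, and set $\Upsilon=0$. Put $\eta=\tilde g-g$ and
$$\varepsilon_m=\|\eta\|_{E^m}(0)+\max_A\|\tilde\rho_A-\rho_A\|_{H^m}(0)+\sup_t\|\mathbf T_\delta-\mathbf T\|_{H^m}.$$
Every $\varepsilon_m$ is finite, and $\varepsilon_{10}\to0$ as $\delta\to0$.

**Step 2: an estimate without loss of derivatives.** Let $S\in C([0,T];C^\infty)$ be small in $C([0,T];H^{10})$. Solve $P(\tilde g)=P(g)+S$ with the data of Step 1. By (F3), the solution exists on the slab and satisfies
$$\|\eta\|_{E^m}(t)\lesssim I_m(t):=\varepsilon_m+\int_0^t\|S\|_{H^m}.$$
We claim that, for $m\ge10$,
$$\|\mathbf T_\delta[\tilde g]-\mathbf T\|_{H^m}(t)\le C_mI_m(t). \tag{7.3}$$
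Here $C_{10}$ is independent of $\delta$ and $S$. For $m>10$, the constant $C_m$ depends only on $m$, $\varepsilon_{m-1}$ and $\sup_t\|S\|_{H^{m-1}}$. The constants in the rest of this step have the same dependence.

There are $O(\delta^{-2})$ beams, each with weight $\delta^2$. So it suffices to estimate one beam, in its coordinates $(t,z)$.

The eikonal equation has the form $\partial_t\tilde u+\mathfrak p(\tilde g,D\tilde u)=0$, with $\mathfrak p$ smooth for $D\tilde u\ne0$. Since $\tilde g$ is close to $g$, the characteristics starting in $|z|<3$ foliate a tube, on which $D\tilde u$ is close to $Du$. Differentiating the characteristic equations shows that a spatial $C^r$ bound for $\tilde g$, with $r\ge2$, gives one for $\tilde u$. Time derivatives of $\tilde u$, and $\partial_t^2\tilde g$, are bounded through the equations.

Put $\sigma=\tilde u-u$ and $\ell=\partial_t+\partial_\xi\mathfrak p(\tilde g,D\tilde u)\cdot D$. The field $\ell$ is proportional to $\tilde L$. Differentiating the equation
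$$\partial_t\sigma+\mathfrak p(g+\eta,Du+D\sigma)-\mathfrak p(g,Du)=0$$
gives, for $|I|\le m$,
$$\ell D^I\sigma=\sum_{|J|\le m}\big(a_{IJ}D^J\sigma+b_{IJ}D^J\eta\big), \tag{7.4}$$
with coefficients bounded in $C^2$ of spacetime.

To justify this bound, give $D^J\eta$ the weight $|J|$ and $D^J\sigma$ the weight $|J|-1$. In each product arising from the chain rule, the weights add up to at most $m$. Keep a factor of largest weight and put the others into the coefficient. Terms without any such factor vanish at $(\eta,D\sigma)=0$, so they also have the form (7.4). The factors in a coefficient have weight at most $m/2$. Their $C^2$ norms thus involve at most $\lfloor m/2\rfloor+3$ derivatives of $\tilde u$ and $\lfloor m/2\rfloor+2$ derivatives of $\tilde g$. By Sobolev embedding these are controlled by the norms at level $\max(10,m-1)$.

Let $\zeta$ be a cutoff supported in the tube, with $\ell\zeta=0$ and $\zeta=1$ for $|z|\le2$. Let $\tilde X^0$ be the norm $X^0$ of the metric $\tilde g$. The wave equation for $\eta$ gives
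$$\sum_{|J|\le m}\|\zeta D^J\eta\|_{\tilde X^0}\lesssim I_m+\|S\|_{H^m}.$$
Multiply (7.4) by $\zeta$, and apply the case $m=0$ of Lemma 3.1 for the metric $\tilde g$. The initial terms are $O(\varepsilon_m)$, because $\sigma|_{t=0}=0$. Summing over $I$ and using Gronwall's inequality, we obtain
$$\sum_{|I|\le m}\|\zeta D^I\sigma\|_{\tilde X^0}(t)\lesssim I_m(t).$$
Commuting $D^I$ with $\Box_{\tilde g}$, we conclude that on $|z|\le2$
$$\|d\tilde u-du\|_{H^m}+\|\Box_{\tilde g}\tilde u-\Box u\|_{H^m}\lesssim I_m .$$

Both $\rho$ and $\tilde\rho$ are supported in $|z|<2$. By (7.1),
$$(\tilde L+\Box_{\tilde g}\tilde u)(\tilde\rho-\rho)=-(\tilde L-L)\rho-(\Box_{\tilde g}\tilde u-\Box u)\rho .$$
The $H^m$ transport estimate gives $\|\tilde\rho-\rho\|_{H^m}\lesssim I_m$. This proves (7.3).

**Step 3: the fixed point.** Put $\Phi(S)=-2(\mathbf T_\delta[\tilde g]-\mathbf T)$. Consider the set of $S\in C([0,T];C^\infty)$ with
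$$\|S\|_{H^m}(t)\le2C_m\varepsilon_me^{2C_mt}\qquad\text{for all }m\ge10,$$
where the constants $C_m$ are chosen recursively. This set is closed and convex. For small $\delta$, Step 2 applies to all its elements, and (7.3) shows that $\Phi$ maps it into itself.

The eikonal and transport equations bound $\partial_t\Phi(S)$ in every $H^m$. So the image of $\Phi$ is relatively compact, by the Arzelà–Ascoli theorem. The same compactness, together with uniqueness for the wave, eikonal and transport equations, shows that $\Phi$ is continuous. The Schauder–Tychonoff theorem gives a fixed point. It is smooth, because $\Phi$ gains time derivatives.

The corresponding metric $g^\delta$ solves (7.2) and tends to $g$ in $C^2$. By (F2), $\operatorname{Ric}(g^\delta)=\mathbf T_\delta[g^\delta]$ on $[0,T]\times W_0$. The initial value of $\tilde\rho_A$ has a smooth square root, and transporting it gives $\tilde F_A$.

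Finally, if $\tilde L_A$ and $\tilde L_B$ were proportional at a point, the two rays through it would coincide. Then $Du_A$ and $Du_B$ would be positively proportional at a point of $\Sigma_0$. The original beams would share a ray, which contradicts Lemma 7.1. ∎

## 8. Proofs of the theorems

**Proof of Theorem 1.** The case $f\equiv0$ is trivial. Otherwise let $K$ be a compact neighbourhood of the given compact set, and construct $g^\delta$ as in Section 7. For small $\delta$, Proposition 2.1 applies to $g^\delta$ and $W_0$. We are in case (a) if $\Sigma^M$ is noncompact, and in case (b) if it is compact.

In (2.1) a single tensor $e_1$ suffices for each beam. At $t=0$ take $e_1=(E_1\otimes E_1-E_2\otimes E_2)/\sqrt2$, where $E_1,E_2$ are obtained by orthonormalizing $\partial_{z^2},\partial_{z^3}$. The amplitudes are $O(\delta)$, so the bounds in Proposition 7.2 give $|d\tilde u_A\otimes h_A'|\le C\delta$. This bound is unaffected by rescaling. Since there are $O(\delta^{-2})$ beams, the sum in (2.7) is bounded independently of $\delta$.

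Take $\delta_i\to0$ and $p_*=2i$, and then choose $\lambda_i$ small enough. We obtain metrics $g_i$ that are vacuum on $K$, converge uniformly to $g$, and satisfy $\|\nabla g_i\|_{L^p}\le C\sqrt p$ for all even $p\le2i$. Hölder's inequality gives the bound for the other values of $p$. Uniform convergence and these bounds imply the weak convergence of the derivatives. ∎

**Proof of Theorem 3.** Let $K$ be a compact neighbourhood of the given compact set. Choose the splitting as in Section 7, and a relatively compact open set $W$ with $J^-(K)\subset[0,T]\times W$.

The integral curves of $\nabla u_A$ are inextendible null geodesics, so they cross every slice. Multiply $F_A$ by a function that is constant along them, equals one on $[0,T]\times\overline W$, and has compact support in $[0,T]\times\Sigma^M$. This produces pairwise transversal beams. Pass to a slab by doubling, as after Lemma 7.1. Case (a) of Proposition 2.1 applies, and (2.6) gives the stated bounds. ∎
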